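\documentclass[reqno,10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Short-range winding and the Brownian web]{Planar forests and flows with short-range winding and their convergence to the Brownian web.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Convergence to the Brownian web is known for many systems of paths that come with a direction of time. We show that in the plane the direction need not be given. Consider a stationary forest with non-crossing edges, or the integral curves of a stationary vector field without zeros, and suppose that it is rapidly mixing together with its winding angle. Paths may turn back and spiral. No drift, Markov property, renewal structure, ellipticity or symmetry is assumed. We prove that the system selects a deterministic axis. Either its transversal fluctuations are subpolynomial, or the flow defined by its strip crossings converges to coalescing Brownian motions. In the second case, a forest that has no long paths running against the others is a single one-ended tree and converges to the Brownian web in the Hausdorff topology, under a moment bound on its edge counts.
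\end{abstract}

\maketitle

\section{Introduction.}

The Brownian web \cite{arratia,tw,finr} is the diffusive limit of many systems of coalescing paths, and a basic problem is to describe its universality class; see \cite{sss}. The first examples were Markovian \cite{nrs,ffw,cfd}. Roy, Saha and Sarkar \cite{rss} treated the non-Markovian Random Directed Forest by means of renewal times. Valle and Zuazn\'abar \cite{vz}, whose paper is our starting point, carried this method to a variant with crossings. They explain that their jump rule was dictated by the need for a renewal structure. Renewal times also underlie the convergence of the Directed Spanning Forest \cite{csst,gs1}, while the invariance principles of \cite{nt,clpz} concern compositions of independent maps. In all these works a direction of time is part of the model.

Without such structure much less is known. Chaika and Krishnan \cite{ck} and Garcia-Sanchez \cite{gs2} describe the components and ends of stationary planar forests. Bakhtin and Li \cite{bl} show that strong mixing alone does not give the integral curves of a planar vector field an asymptotic direction, even when the field takes values in a quadrant. Blondel, Hil\'ario and Teixeira \cite{bht} obtain a law of large numbers for directed non-crossing paths under a quantitative mixing condition, but no central limit theorem.

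Our aim is to derive the Brownian web from planarity and short-range dependence. The direction of a path can be lifted to a real angle $\theta$, its winding. In a directed model $\theta$ stays in an interval of length $\pi$. We let it take any real value, and ask only that the paths and their winding be stationary and rapidly mixing. A typical example is the family of integral curves of $e^{i\theta}$, where $\theta$ is a smooth Gaussian field with finite range and large variance. These curves move in all directions, and it is not clear beforehand that they prefer any. When $\theta$ is a multiple of the Gaussian free field the corresponding curves are SLE curves \cite{ms}. We show that short-range winding always produces an axis, and that the Brownian web is then the only non-degenerate limit of the strip crossings.

The proof replaces renewal times by a comparison between the paths of largest and of smallest winding. The former give a subadditive barrier and the latter a superadditive one. By planarity the first barrier lies below the second, which forces both to be almost additive. Planarity is essential here, so the crossing model of \cite{vz} is not among our examples.

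Section \ref{sec:main} contains the definitions, the statements and the plan of the proof.

\section{Planar networks and the Brownian web.}\label{sec:main}

We identify $\R^2$ with $\mathbb C$ and write $B(z,L)$ for a closed disc. A \emph{network} is one of the following two objects.
\begin{enumerate}
\item[(i)] A \emph{forest}: a non-empty, locally finite family of oriented segments, called edges, which meet only at common endpoints. Every endpoint has exactly one outgoing edge. Each edge $f$ has direction $e^{i\theta(f)}$ for a given $\theta(f)\in\R$, and $|\theta(f')-\theta(f)|<\pi$ when $f'$ follows $f$. The path from a point of the forest follows the edges forward.
\item[(ii)] A \emph{flow}: a locally Lipschitz function $\theta:\R^2\to\R$. The paths are the forward integral curves of $e^{i\theta}$.
\end{enumerate}
By the theorem of turning tangents there are no cycles. Hence all paths are simple and unbounded; for flows this uses the Poincar\'e--Bendixson theorem. An \emph{arc} is a non-trivial compact piece of a path. Its initial and final points are usually called $p$ and $q$.

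For a random network let $\mathcal F_A$ be the completed $\sigma$-field generated by its restriction to $A\subset\R^2$, including $\theta$. We write $O(L^{-\infty})$ for a quantity that is $O(L^{-m})$ for every $m$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(L^{-\infty})$. Such bounds are always uniform in the location of the event, so polynomially many of them hold simultaneously. We assume throughout:
\begin{enumerate}
\item[(S)] The law of the network is invariant under the translations of $\Z^2$.
\item[(M)] For each $\eps>0$ we have $\pr[E\cap E']-\pr[E]\pr[E']=O(L^{-\infty})$, uniformly over $E\in\mathcal F_A$ and $E'\in\mathcal F_{A'}$ with $\diam(A\cup A')\le L$ and $\operatorname{dist}(A,A')\ge L^\eps$.
\end{enumerate}
Condition (M) holds for finitely dependent networks, and for finitary factors of independent variables whose coding radius has all moments.

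\begin{theorem}\label{axis}
There is a deterministic unit vector $\mathbf e$ with the following property. Use orthonormal coordinates $(x,y)$ in which $\mathbf e=(1,0)$. For every $\eps>0$, w.o.p.,
\begin{enumerate}
\item[(i)] the oscillation of $y$ on every arc in $B(z,L)$ is at most $L^{1/2+\eps}$;
\item[(ii)] some arc crosses the rectangle $z+[0,L]\times[0,L^{1/2+\eps}]$ from left to right.
\end{enumerate}
\end{theorem}

The coordinate $x$ will play the role of time. A \emph{crossing of $[s,t]$} is an arc, of either orientation, that joins the lines $x=s$ and $x=t$ and otherwise lies strictly between them. Its \emph{left end} and \emph{right end} are the ordinates of its endpoints on these two lines. Put
$$
\Phi_{s,t}(y):=\sup\{\text{right ends of the crossings of $[s,t]$ with left end at most $y$}\}
$$
for $t>s$, and $\Phi_{s,t}(y):=y$ for $t\le s$. Our main result needs no further hypothesis.

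\begin{theorem}\label{goal}
There is a constant $\sigma\ge0$ such that the following holds.
\begin{enumerate}
\item[(i)] If $\sigma=0$, the network is \emph{rigid}: Theorem \ref{axis} holds with $L^\eps$ in place of $L^{1/2+\eps}$.
\item[(ii)] If $\sigma>0$ and $(s^a_n,y^a_n)\to(s^a,y^a)$ for $a=1,\dots,m$, then the functions
$$
t\mapsto\frac{\Phi_{ns^a_n,\,nt}(\sigma\sqrt n\,y^a_n)}{\sigma\sqrt n}
$$
converge jointly in distribution, locally uniformly, to coalescing standard Brownian motions started from $y^a$ at the times $s^a$.
\end{enumerate}
\end{theorem}

To pass from crossings to whole paths we must know whether the paths agree on an orientation of the axis. Let $c(L)$ be the probability that $B(0,L)$ contains an arc with $x(q)\le x(p)-L$. The network has \emph{counterflow} if $\liminf_{L\to\infty}c(L)>0$.

If the path from $z$ tends to $x=+\infty$, let $\pi^z(j)$, for integers $j>x(z)$, be the ordinate of its first visit to the line $x=j$, and interpolate linearly. Let $\mathcal X_n$ be the closure of the set of all rescaled paths $t\mapsto\pi^z(nt)/(\sigma\sqrt n)$.

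The closure is taken in the space $\Pi$ of \cite{finr}, which consists of continuous paths with starting times in a compactified plane. Let $\mathcal H$ be the space of compact subsets of $\Pi$ with the Hausdorff metric. By \cite[Theorem 2.1]{finr}, the closure of a system of coalescing Brownian motions started from the rational points is a random element $\mathcal W$ of $\mathcal H$. This is the Brownian web.

\begin{theorem}\label{web}
Suppose that there is no counterflow.
\begin{enumerate}
\item[(i)] For every $\eps>0$, w.o.p.\ every arc $\gamma$ that meets $B(z,L)$ and has diameter at least $L^\eps$ satisfies $\diam\gamma\le2(x(q)-x(p))$. Almost surely all paths have asymptotic direction $\mathbf e$.
\item[(ii)] For a flow with $\sigma>0$, Theorem \ref{goal}(ii) holds with $\pi^{(s,y)}(t)$ in place of $\Phi_{s,t}(y)$.
\item[(iii)] Consider a forest with $\sigma>0$ in which the number of edges meeting $B(0,1)$ has all moments. Almost surely it is a single tree with no bi-infinite path, and $\mathcal X_n\to\mathcal W$ in distribution in $\mathcal H$.
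\end{enumerate}
\end{theorem}

For vector fields the winding need not be supplied. In the Gaussian example of the introduction, both rigidity and counterflow can be excluded.

\begin{theorem}\label{fields}
\begin{enumerate}
\item[(i)] Let $b$ be a locally Lipschitz planar vector field without zeros, whose law is invariant under all translations and satisfies \textup{(M)}. Suppose that the oscillation on $B(0,1)$ of a continuous argument of $b$ has all moments. Then Theorems \ref{axis}--\ref{web} apply to the integral curves of $b$.
\item[(ii)] Let $\theta$ be a centred stationary $C^1$ Gaussian field whose covariance is radial and compactly supported. Suppose that its spectral density is at least $c(1+|k|)^{-m}$ for some $c,m>0$. Then the flow of $e^{i\theta}$ has no counterflow and $\sigma>0$.
\end{enumerate}
\end{theorem}

Any positive multiple of a sufficiently smooth Wendland function \cite{wendland} is a covariance as in (ii). In particular the variance can be arbitrarily large.

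\begin{remark}
Both exceptional behaviours occur. Parallel lines are rigid. Coalescing simple random walks together with their dual walks form a finitely dependent forest with counterflow. So does the single curve that runs between these two trees, which is the discrete model of the true self-repelling motion \cite{tw}. This is why the unconditional statement is made for $\Phi$. We do not prove that being a single one-ended tree excludes these behaviours, nor do we know whether $\theta$ can be dropped from the hypotheses for forests.
\end{remark}

\begin{remark}
In the Directed Spanning Forest one takes $\theta\in(0,\pi)$. In the forest associated with a domino tiling by Temperley's bijection, $\theta$ is an affine function of the height \cite{kenyon}, so (S) and (M) concern the height field. Theorem \ref{axis} shows that a network satisfying (S) and (M) is never invariant in law under a rotation of order three or more.
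\end{remark}

In Section \ref{sec:angle} we prove the topological lemma on which everything rests. In Section \ref{sec:extreme} we show that the angles of long arcs are bounded. Section \ref{sec:barriers} introduces the two barriers, and Section \ref{sec:fluct} proves Theorems \ref{axis} and \ref{goal}(i). Sections \ref{sec:I}, \ref{sec:BE} and \ref{sec:T} treat the analogues of the convergence conditions $I$, $B$, $E$ and $T$ of \cite{finr,nrs}. Theorem \ref{fields} is proved in Section \ref{sec:gauss} and the Appendix. Throughout, $\eps>0$ is arbitrarily small, $L$ is large, and $C$ may change from line to line.

\section{The angle of an arc.}\label{sec:angle}

Let $\gamma:[0,1]\to\mathbb C$ be an arc. On $\{s<t\}$ the chord $\gamma(t)-\gamma(s)$ has a unique continuous argument $a(s,t)$ that tends to $\theta$ when the chord shrinks to a smooth point of $\gamma$. We call $a(\gamma):=a(0,1)$ the \emph{angle} of $\gamma$. We also write $a(m,m')$ for the angle of the subarc between two points $m,m'$ of $\gamma$.

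Two paths that meet coincide afterwards. This gives:
\begin{enumerate}
\item[(N)] Suppose that two arcs lie in the interior of a compact convex set, except for their endpoints, which are four distinct boundary points. Then the endpoints do not alternate along the boundary.
\end{enumerate}
In particular, if two crossings of a strip have strictly ordered left ends, their right ends are weakly ordered in the same way.

Until the end of Section \ref{sec:I} we use only (S), (M), (N), the local boundedness of $\theta$ and the existence of long arcs. These properties survive rotations, reflections, the addition of a multiple of $2\pi$ to $\theta$, and the reversal of all arcs, which adds $\pi$ to the angles. We use these symmetries freely. In (S), $\Z^2$ is then replaced by an isometric copy, called \emph{the lattice}.

For $\beta\in\R$, a \emph{$\beta$-crossing} of a strip orthogonal to $e^{i\beta}$ is an arc that joins the two sides of the strip, otherwise lies strictly inside it, and has angle in $(\beta-\frac\pi2,\beta+\frac\pi2)$. Here $\beta$ is not taken modulo $2\pi$. By continuity, all its initial and final subarcs have angles in the same interval.

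The next lemma is a mean value theorem for the angle. The passage to logarithmic coordinates follows the use of polar coordinates in Florio's theorem on torsion and linking numbers \cite{florio}.

\begin{lemma}\label{mvt}
Let $\gamma$ be an arc from $p$ to $q$ with $|a(\gamma)-\beta|<\frac\pi2$, and let $0\le d_1<d_2\le\langle q-p,e^{i\beta}\rangle$. Then $\gamma$ contains a $\beta$-crossing of $\{d_1\le\langle z-p,e^{i\beta}\rangle\le d_2\}$. The part of $\gamma$ before this crossing, if it is not a point, has angle in $[\beta-\frac\pi2,\beta+\frac\pi2]$.
\end{lemma}

\begin{proof}
We may take $p=0$ and $\beta=0$. Put $x(t)=\operatorname{Re}\gamma(t)$. Let $\tau$ be the first time at which $x(t)\ge d_2$ and $|a(0,t)|<\frac\pi2$; such times form a closed set containing $1$. Let $\rho$ be the last time before $\tau$ at which $x=d_1$. On $(\rho,\tau]$ we have $x>0$, and so $|a(0,\cdot)|<\frac\pi2$. This gives the last assertion. By the minimality of $\tau$ it also shows that $\gamma[\rho,\tau]$ crosses the strip. It remains to find the angle of this subarc.

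The curve $\Lambda(t)=\log|\gamma(t)|+ia(0,t)$, $t>0$, is injective. The quotient
$$
\frac{\gamma(t)-\gamma(s)}{\Lambda(t)-\Lambda(s)}
$$
extends to a continuous non-vanishing function on $\{0<s\le t\}$, equal to $\gamma(t)$ on the diagonal. Let $b(s,t)$ be its continuous argument with $b(t,t)=a(0,t)$. Then $\tilde a=a-b$ is a continuous argument of $\Lambda(t)-\Lambda(s)$.

Fix a small $s>0$. As $t\downarrow s$, $\tilde a(s,t)$ tends to $\theta(\gamma(s))-a(0,s)$, which is small. Moreover $|\gamma(t)|>|\gamma(s)|$ for all $t>s$. Hence $|\tilde a(s,\tau)|<\frac\pi2$ for small $s$. If $\tilde a(s,\tau)=\pm\pi$ for some $s<\tau$, then $a(0,s)=a(0,\tau)$ and $|\gamma(s)|>|\gamma(\tau)|$, contrary to the choice of $\tau$. So $|\tilde a(s,\tau)|<\pi$ for all $s\in(0,\tau)$.

As $s\uparrow\tau$ we have $b(s,\tau)\to a(0,\tau)$, and therefore $|a(s,\tau)|<\frac{3\pi}2$ for $s$ close to $\tau$. Since $\cos a(s,\tau)>0$ for $\rho\le s<\tau$, it follows that $|a(\rho,\tau)|<\frac\pi2$.
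\end{proof}

An \emph{$\ell$-step} is an arc that runs from a point $p$ to its first visit to $\partial B(p,\ell)$.

\begin{corollary}\label{steps}
Let $\gamma$ be an arc from $p$ to $q$ and let $0<\delta\le\frac\pi2$. If $|q-p|\sin\delta\ge\ell$, then $\gamma$ contains an $\ell$-step with angle larger than $a(\gamma)-\delta$. If $|q-p|\sin\delta\ge10\ell$, it contains two such steps whose starting points are at least $9\ell$ apart. Moreover $a(\gamma)\le\sup_\gamma\theta$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{mvt} with $\beta=a(\gamma)+\frac\pi2-\delta$ and with $[d_1,d_2]$ equal to $[0,\ell]$ or $[9\ell,10\ell]$. Take the initial $\ell$-step of each crossing. For the last claim, note that a $\beta$-crossing starts with $\theta\ge\beta-\frac\pi2$, and let $\delta\to0$.
\end{proof}

\section{Extreme angles.}\label{sec:extreme}

We now define the largest and the smallest angle that are visible at large scales. They are analogues of the upper and lower speeds of \cite{bht}, and the renormalization below is of the same kind as there.

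Call $\alpha$ \emph{excluded} if, for every $\eps>0$, w.o.p.\ no arc in $B(z,L)$ has $|q-p|\ge L^\eps$ and angle larger than $\alpha$. Let $\alpha_+$ be the infimum of the excluded values. Define $\alpha_-$ symmetrically, using small angles.

Let $P(\alpha,\ell)$ be the supremum over $z$ of the probability that an $\ell$-step with angle larger than $\alpha$ starts in $B(z,\ell)$. Corollary \ref{steps} and a union bound show that
\begin{equation}\label{crit}
P(\alpha,\ell)=O(\ell^{-\infty})\quad\Longrightarrow\quad\alpha_+\le\alpha .
\end{equation}
It is enough to have the hypothesis along a sequence $\ell_k\to\infty$ with $\ell_{k+1}\le\ell_k^2$, since one can use $\ell_k\in[L^{\eps/4},L^{\eps/2}]$.

\begin{proposition}\label{finite}
We have $-\infty<\alpha_-\le\alpha_+<\infty$.
\end{proposition}

\begin{proof}
Let $L=\ell^{3/2}$ and cover $B(z,2L)$ by $C\ell$ discs of radius $\ell$. Corollary \ref{steps} with $\delta=20\ell^{-1/2}$ and (M) give
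$$
P(\alpha+20\ell^{-1/2},\ell^{3/2})\le C\ell^2P(\alpha,\ell)^2+O(\ell^{-\infty}),
$$
uniformly in $\alpha$. Fix a large $\ell_0$. Since $\theta$ is locally bounded, the last claim of Corollary \ref{steps} and (S) provide $\alpha_0$ with $P(\alpha_0,\ell_0)\le\ell_0^{-10}$.

Put $\ell_{k+1}=\ell_k^{3/2}$, $\alpha_{k+1}=\alpha_k+20\ell_k^{-1/2}$ and $P_k=P(\alpha_k,\ell_k)$. By induction $P_k\le\ell_k^{-10}$. If $P_k=O(\ell_k^{-m})$ with $m\ge10$, the recursion improves $m$ to $(4m-4)/3\ge m+2$. So $P_k=O(\ell_k^{-\infty})$, and \eqref{crit} gives $\alpha_+\le\lim\alpha_k<\infty$. By reflection $\alpha_->-\infty$.

If $\alpha_+<\alpha_-$, then w.o.p.\ no $L$-step starts in $B(0,L)$. This is impossible because paths are unbounded.
\end{proof}

We take $\mathbf e=e^{i\alpha_+}$ and rotate the network so that $\alpha_+=0$.

\section{The two barriers.}\label{sec:barriers}

Define
$$
U_{s,t}(y):=\sup\{\text{right ends of the $0$-crossings of $[s,t]$ with left end at most $y$}\},
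$$
with $\sup\emptyset=-\infty$ and $U_{s,s}(y)=y$. This resembles the right edge of oriented percolation \cite{durrett}. A $0$-crossing may backtrack a long way. The next lemma shows that it cannot gain height by doing so, because this would require an angle larger than $\alpha_+$.

\begin{lemma}\label{geometry}
Fix $\eta\in(0,\frac12]$ and put $r=L^\eps$. W.o.p.\ the following holds for every $0$-crossing $\gamma$ of an interval $[s,u]\subset[-L,L]$ with $y(p)\le L$ and $y(q)\ge-L$.
\begin{enumerate}
\item[(i)] Let $m$ precede $m'$ on $\gamma$. Suppose that $x\le x(m')$ on the part of $\gamma$ up to $m$, or that $x\ge x(m)$ on the part from $m'$ on. Then
$$y(m')\le y(m)+\eta\big(x(m')-x(m)\big)+r.$$
\item[(ii)] Some highest point of $\gamma$ is within distance $r$ of the first visit of $\gamma$ to a vertical line. Some lowest point is within distance $r$ of the last visit to a vertical line.
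\end{enumerate}
\end{lemma}

\begin{proof}
W.o.p., for all $R\in\{L,L+1,\dots\}$, every arc in $B(0,R^2)$ with chord of length at least $R^\eps$ has angle at most $\arctan\eta$. Take the least such $R$ with $\gamma\subset B(0,R^2)$.

In the first case of (i), start from $|a(p,m')|<\frac\pi2$ and move the first point from $p$ to $m$. The cosine of the angle stays non-negative, so $|a(m,m')|\le\frac\pi2$. In the second case start from $a(m,q)$ instead. This proves (i) with $R^\eps$ in place of $r$. Taking $m=p$, and then $m'=q$, we get $|y|\le2L+R^\eps$ on $\gamma$. Hence $R=L$.

For (ii), let $m'$ be a highest point. We may assume $y(m')>y(p)$, since otherwise $p$ will do. Then $a(p,m')\in(0,\frac\pi2)$, and $a(\cdot,m')$ stays in $[0,\pi]$ because its sine is non-negative. On the part of $\gamma$ up to $m'$, let $m$ be the first point at which $x$ is maximal. It is a first visit. If $m\ne m'$ then $a(m,m')\in[\frac\pi2,\pi]$, so $|m'-m|<r$. The lowest point is treated in the same way, starting from $q$.
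\end{proof}

We shall apply the lemma around other centres and with constant multiples of $L$. Part (i) applies when $m$ is the first visit to $x=t$ and $m'$ is the last visit to $x=t'\ge t$. The parts of $\gamma$ before $m$ and after $m'$ are then $0$-crossings. So, on the event of the lemma,
\begin{equation}\label{comp}
U_{s,u}(y)\le U_{t',u}\big(U_{s,t}(y)+t'-t+r\big),\qquad -L\le s\le t\le t'\le u\le L,
\end{equation}
provided that $y\le L$ and $U_{s,u}(y)>-L$.

For $z=(s,y)$ let $\xi(z,L)$ be $U_{s,s+L}(y)-y$ truncated to $[-L,L]$. By Lemma \ref{geometry}(i), w.o.p.\ the upper truncation has no effect, and $\xi(z,L)$ agrees with a variable determined by the network in $z+[0,L]\times[-2L,2L]$. Whenever we apply (M), we first replace variables by such local versions. The cost is $O(L^{-\infty})$.

\begin{lemma}\label{sub}
Fix $c>0$. Let $\ell_1,\dots,\ell_N\ge L^c$ and suppose that $g:=L-\sum\ell_j\ge(N+1)L^c$. Let $z,z_1,\dots,z_N$ be arbitrary points, and let $\xi_j$ be independent with the laws of $\xi(z_j,\ell_j)$. Then, uniformly in all these data and in $v$,
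$$
\pr[\xi(z,L)>v+2g]\le\pr[\xi_1+\dots+\xi_N>v]+O(L^{-\infty}).
$$
\end{lemma}

\begin{proof}
Write $z=(s,y)$, $g'=g/(N+1)$ and $r=L^{c/2}$. Divide $[s,s+L]$ into blocks of lengths $\ell_j$ alternating with $N+1$ gaps of length $g'$. Let $s_j$ be the start of block $j$, and put $Z_0=\lceil y\rceil$. Given $Z_{j-1}$, choose a lattice translate $z_j'$ of $z_j$ within distance $1$ of $(s_j,Z_{j-1}+g'+r+3)$, and put
$$Z_j=\lceil y(z'_j)+\xi(z'_j,\ell_j)\rceil .$$
Repeated use of \eqref{comp} shows that w.o.p.\ $y+\xi(z,L)\le Z_N+g'+r+1$. If $\xi(z,L)=-L$ this bound is trivial.

The variable $Z_{j-1}$ takes $O(L)$ values. It depends on a region at distance at least $g'-2$ from the region of block $j$. Summing over its values and using (M) and (S), we see that $Z_j$ is stochastically smaller than $Z_{j-1}+\xi_j+g'+r+5$, with $\xi_j$ independent of $Z_{j-1}$, up to an error $O(L^{-\infty})$ in the tails. The claim follows because $(N+1)(g'+r+5)\le2g$.
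\end{proof}

Subadditivity and the definition of $\alpha_+$ now give a very precise lower bound on the mean.

\begin{proposition}\label{mean}
For $\eps\in(0,\frac12)$ and all large $L$ we have $\esp[\xi(z,L)]\ge-9L^\eps$ for every $z$.
\end{proposition}

\begin{proof}
Suppose that this fails for some $z$ and a large $L_0$. Put $L_{k+1}=2L_k+L_k^\eps$, so that $L_k\le2^{k+1}L_0$, and let $m_k=\esp[\xi(z,L_k)]$. Lemma \ref{sub} gives $m_{k+1}\le2m_k+3L_k^\eps$. Therefore $2^{-k}m_k\le m_0+8L_0^\eps$, and $m_k\le-\kappa L_k$ for all $k$ and some $\kappa\in(0,1)$.

For large $L$ choose $\ell=L_k\in[\sqrt L,3\sqrt L]$. Apply Lemma \ref{sub} with $\lfloor(L-L^{3/4})/\ell\rfloor$ copies of $\xi(z,\ell)$. By Hoeffding's inequality,
\begin{equation}\label{down}
\xi(z',L)\le-\kappa L/2\quad\text{w.o.p., uniformly in }z'.
\end{equation}

Put $\eta=\kappa/7$, and consider an $L'$-step from $p$ with angle in $(-\eta,\eta]$. Let $s=\lceil x(p)\rceil$ and $L=L'\cos\eta-1$. By Lemma \ref{mvt} the step contains a $0$-crossing of $[s,s+L]$. This crossing ends in $B(p,L')$, so its right end is at least $y(p)-2\eta L$. The part of the step before it has angle in $[-\frac\pi2,\frac\pi2]$ and horizontal displacement less than $1$. Since $\frac\pi4$ is excluded, w.o.p.\ the left end is at most $y(p)+L^\eps$.

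Thus $\xi(z',L)>-\kappa L/2$ at the point $z'=(s,\lceil y(p)+L^\eps\rceil)$. By \eqref{down} and a union bound, w.o.p.\ no such step starts in a given disc of radius $L'$. Angles larger than $\eta$ are excluded too, so $P(-\eta,L')=O(L'^{-\infty})$. Now \eqref{crit} gives $\alpha_+\le-\eta$, a contradiction.
\end{proof}

\begin{corollary}\label{parallel}
The difference $\alpha_+-\alpha_-$ is a multiple of $\pi$.
\end{corollary}

\begin{proof}
For each $\eta>0$, Lemma \ref{geometry}(i) gives $\xi(z,L)\le\eta L$ w.o.p. With Proposition \ref{mean} this implies that $\xi(z,L)/L\to0$ in probability, uniformly in $z$. By Lemma \ref{geometry}(i) again, for each $\eta>0$, with probability tending to one there is a $0$-crossing of $[-L,L]$ inside $\{|y|<\eta L\}$.

By reflection the same holds for the strip of this width around the line $\R e^{i\alpha_-}$. Suppose that the two lines differ and that $\eta$ is small. Then the two arcs cross the parallelogram in which the strips intersect, each between its own pair of opposite sides. This contradicts (N).
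\end{proof}

Thus $\alpha_-$-crossings also cross vertical strips. Define
$$
D_{s,t}(y):=\inf\{\text{right ends of the $\alpha_-$-crossings of $[s,t]$ with left end at least $y$}\},
$$
and let $\zeta(z,L)$ be $D_{s,s+L}(y)-y$ truncated to $[-L,L]$. Reverse all arcs if $\alpha_-/\pi$ is odd, shift $\theta$ by a multiple of $2\pi$, and reflect in the horizontal axis. This turns $D$ into the barrier $U$ of another network. Hence every statement about $U$ has a mirror image for $D$. In particular $\esp[\zeta(z,L)]\le9L^\eps$. On the other hand, (N) gives
\begin{equation}\label{order}
U_{s,t}(y)\le\Phi_{s,t}(y)\le D_{s,t}(y+1),
\end{equation}
and so $\xi(z,L)\le\zeta(z+i,L)+1$. The two bounds on the means now yield the central estimate:
\begin{equation}\label{key}
|\esp[\xi(z,L)]|+\esp\big|\zeta(z+i,L)-\xi(z,L)\big|=O(L^\eps)\qquad\text{for every }\eps>0.
\end{equation}

\section{Transversal fluctuations.}\label{sec:fluct}

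Call $\chi\in(0,1]$ \emph{admissible} if, for every $\eps>0$, w.o.p.\ $\xi(z,L)\le L^{\chi+\eps}$ and $\zeta(z,L)\ge-L^{\chi+\eps}$.

\begin{lemma}\label{half}
The exponent $1/2$ is admissible.
\end{lemma}

\begin{proof}
Clearly $1$ is admissible. Let $\chi$ be admissible, and let $\xi^*$ be $\xi(z,\ell)$ truncated to $[-\ell^{\chi+\eps},\ell^{\chi+\eps}]$. W.o.p.\ $\xi(z,\ell)\le\xi^*\le\zeta(z+i,\ell)+1$, so $\esp[\xi^*]=O(\ell^\eps)$.

Put $\chi'=2\chi/(1+2\chi)$. Apply Lemma \ref{sub} with $N=\lfloor L^{\chi'}\rfloor$ blocks of equal length $\ell$ and with $g=(N+1)L^\eps$. By Hoeffding's inequality, w.o.p.
$$
\xi(z,L)\le L^{3\eps}\big(N+\sqrt N\,\ell^\chi\big)\le CL^{\chi'+3\eps}.
$$
The same argument applies to $\zeta$, so $\chi'$ is admissible. The iterates of $\chi\mapsto\chi'$ converge to $1/2$.
\end{proof}

\begin{lemma}\label{confine}
Let $\chi\le1/2$ be admissible and put $w=L^{\chi+\eps}$. W.o.p.:
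\begin{enumerate}
\item[(i)] $U_{t,t'}(y)\le y+w$ and $D_{t,t'}(y)\ge y-w$ for all $(t,y)\in B(z,2L)$ and $t<t'\le t+L$;
\item[(ii)] the rectangle $z+[0,L]\times(0,w)$ contains a $0$-crossing and an $\alpha_-$-crossing joining its vertical sides;
\item[(iii)] the oscillation of $y$ on every arc in $B(z,L)$ is at most $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $r=L^{\eps/4}$. If $t'-t\le L^{\eps/2}$, (i) follows from Lemma \ref{geometry}(i). Otherwise \eqref{comp} allows us to round $t,t',y$ to integers at a cost $O(r)$, and we use admissibility and a union bound.

For (ii), take $z$ as the origin. By \eqref{key} and the lower bound on $\zeta$, we have $\xi(0,L)>-w$ with probability tending to one. In that case there is a $0$-crossing of $[0,L]$ with left end at most $0$ and right end larger than $-w$. By (i), its first visits to vertical lines have heights at most $w$, and its last visits have heights at least $-2w$. By Lemma \ref{geometry}(ii) it stays in $\{|y|\le3w\}$.

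So every horizontal $L\times6w$ rectangle contains a $0$-crossing with probability at least $\frac12$. Stack $\lfloor L^\eps\rfloor$ such rectangles with gaps of height $w$. By (M), w.o.p.\ one of them contains a $0$-crossing. Since $\eps$ is arbitrary, this and its mirror image prove (ii).

An arc with a larger oscillation would cross one of these rectangles vertically. Thus (iii) follows from (N) and from (ii), applied with length $4L$ and a smaller $\eps$.
\end{proof}

Lemmas \ref{half} and \ref{confine} prove Theorem \ref{axis}. By (ii), (iii) and (N) they also show that, w.o.p., $\xi(z,L)$ and $\zeta(z,L)$ are bounded by $L^{\chi+\eps}$ in absolute value and are determined by the network in $z+[0,L]\times[-L^{\chi+\eps},L^{\chi+\eps}]$.

\begin{proposition}\label{variance}
There is $\sigma\ge0$ such that, for every admissible $\chi\le\frac12$, the second moments of $\xi(z,L)$ and $\zeta(z,L)$ equal $\sigma^2L+O(L^{\chi+\eps})$. If $\sigma=0$, then every $\chi>0$ is admissible.
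\end{proposition}

\begin{proof}
Put $g=L^\eps$ and $X=\xi(0,L+g)$. Let $X'$ be a sum of one or two independent variables distributed as $\xi(z_j,\ell_j)$, where $\sum\ell_j=L$ and $\ell_j\ge\sqrt L$. By Lemma \ref{sub}, the function $\pr[X>v+2g]-\pr[X'>v]$ is at most $O(L^{-\infty})$. By \eqref{key} its integral is $O(g)$. Therefore
$$\int\big|\pr[X>v]-\pr[X'>v]\big|\,dv=O(g).$$
Both variables are $O(L^{\chi+\eps})$ w.o.p., so their second moments differ by $O(L^{\chi+2\eps})$.

Write $V(L)=\esp[\xi(0,L)^2]$. Comparing the different choices of $X'$, we get
$$
\esp[\xi(z,L)^2]=V(L)+O(L^{\chi+2\eps}),\qquad V(L)=V(\ell_1)+V(\ell_2)+O(L^{\chi+2\eps}).
$$
Hence $f(L)=\lim_k2^{-k}V(2^kL)$ exists and differs from $V(L)$ by $O(L^{\chi+2\eps})$. It is additive and non-negative, so $f(L)=\sigma^2L$. The claim for $\zeta$ follows from \eqref{key}.

If $\sigma=0$, repeat the proof of Lemma \ref{half} with $\chi'=\chi/(1+\chi)$. The variance of $\xi^*$ is now $O(\ell^{\chi+\eps})$, so Bernstein's inequality gives, w.o.p.,
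$$
\xi(z,L)\le L^{3\eps}\big(N+\sqrt{N\ell^\chi}+\ell^\chi\big)\le CL^{\chi'+3\eps}.
$$
The iterates of this map $\chi\mapsto\chi'$ converge to $0$.
\end{proof}

Together with Lemma \ref{confine}, this proves Theorem \ref{goal}(i).

\section{Condition $I$.}\label{sec:I}

Suppose that $\sigma>0$. We compare $\Phi$ with a composition of almost independent monotone maps. The limit is then identified through its martingales, as in \cite{nt}.

Let $N=\lfloor n^{1/5}\rfloor$, $\ell=n/N$, $t_j=j\ell$, $r=n^\eps$ and $h=n^{2/5+\eps}$. For integers $y$ put
$$
\Psi_j(y)=\big\lceil U_{t_j+r,\,t_{j+1}}(y+2r)\big\rceil .
$$
A \emph{chain} is a sequence with $Y_{j+1}=\Psi_j(Y_j)$. We follow chains for $O(N)$ steps. Since $\Psi_j$ is non-decreasing, the difference of two chains never changes sign.

W.o.p.\ $\Psi_j(y)-y$ agrees with a variable that is bounded by $h$ and determined by the network in $[t_j+r,t_{j+1}]\times[y-h,y+h]$. Use these versions. Consider finitely many chains, each with its initial value determined by a region of polynomial size to the left of its starting time. Let $\mathcal G_j$ be generated by their values up to index $j$, and put $\Delta Y_j=Y_{j+1}-Y_j$. Apply (M) to each of the polynomially many values of $(Y_j,Y'_j)$, and use \eqref{key} and Proposition \ref{variance}. Up to errors that are $O(n^{-\infty})$ in $L^1$, we get
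\begin{equation}\label{chain}
\begin{gathered}
|\Delta Y_j|\le h,\qquad\esp[\Delta Y_j|\mathcal G_j]=O(r),\qquad\esp[(\Delta Y_j)^2|\mathcal G_j]=\sigma^2\ell+o(\ell),\\
\esp[\Delta Y_j\,\Delta Y'_j|\mathcal G_j]=o(\ell)\quad\text{on }\{|Y_j-Y_j'|>3h\}.
\end{gathered}
\end{equation}

Given $(s,y)$, choose $j_0$ with $t_{j_0}\in[s+\ell,s+2\ell)$, and start a chain at $Y_{j_0}=\lceil U_{s,t_{j_0}}(y)\rceil$. If $s$ is a grid time and $y\in\Z$, we may instead start it from $y$ at time $s$. By \eqref{comp}, w.o.p.\ $U_{s,t_j}(y)\le Y_j$ for all $j$. By \eqref{key} and \eqref{chain}, the means of the two sides differ by $O(Nr)$. With the barriers truncated as in $\xi$ and $\zeta$, we obtain
\begin{equation}\label{close}
\esp\big|Y_j-U_{s,t_j}(y)\big|+\esp\big|D_{s,t_j}(y+1)-U_{s,t_j}(y)\big|=O(Nr).
\end{equation}

\begin{proof}[Proof of Theorem \ref{goal}(ii)]
The sum of \eqref{close} over $j$ is $O(N^2r)=o(\sqrt n)$. If $t>s$ and $0\le t_j-t\le2\ell$, then \eqref{comp}, its mirror image, \eqref{order} and Lemma \ref{confine}(i) give, w.o.p.,
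$$
U_{s,t_j}(y)-2h\le U_{s,t}(y)\le\Phi_{s,t}(y)\le D_{s,t}(y+1)\le D_{s,t_j}(y+1)+2h.
$$
So on time intervals of length $O(n)$, the uniform distance between $\Phi_{s,\cdot}(y)$ and its chain is $o(\sqrt n)$ in probability. It suffices to treat the chains $Y^a$ associated with the $m$ starting points.

By \eqref{chain}, each $Y^a/(\sigma\sqrt n)$ is a martingale plus a drift whose total variation tends to zero. Its jumps tend to zero uniformly, and its predictable quadratic variation tends to $t-s^a$. We apply the standard limit theorems for martingales \cite[Chapters VI and IX]{js}. The rescaled chains and their covariations are tight. Every subsequential limit $(B^a)$ consists of Brownian motions with respect to a common filtration, and $\langle B^a,B^b\rangle$ is constant on the intervals where $B^a\ne B^b$.

Since $Y^a-Y^b$ never changes sign, $|B^a-B^b|$ is a martingale after time $s^a\vee s^b$. Being non-negative, it is absorbed at zero. By L\'evy's characterization, applied between successive starting and meeting times, the $B^a$ are coalescing Brownian motions.
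\end{proof}

\section{Conditions $B$ and $E$.}\label{sec:BE}

In this section and the next there is no counterflow. We first turn this assumption into a quantitative one.

\begin{proof}[Proof of Theorem \ref{web}(i) and (ii)]
Let $L\le L'\le100L$. An arc counted by $c(L')$ crosses a strip of width $L$ from right to left. By Theorem \ref{axis}, w.o.p.\ this crossing lies in $B(v,L)$ for one of a fixed set of at most $C$ lattice points $v$. If $L'=100L$, there are two such crossings at distance at least $90L$. Hence
$$
c(L')\le Cc(L)+O(L^{-\infty}),\qquad c(100L)\le Cc(L)^2+O(L^{-\infty}).
$$
Start from a large $L_0$ for which $c(L_0)$ is small. The second inequality shows that $c(100^kL_0)\to0$, and then that the decay is faster than any exponential in $k$. By the first inequality, $c(L)=O(L^{-\infty})$.

Consider arcs of diameter $d\in[R,R+1]$ that meet a given unit disc. Outside an event of probability $O(R^{-\infty})$, none of them backtracks by $R/10$, and $y$ oscillates on each by at most $R/10$. Then $d\le x(q)-x(p)+3R/10$. A union bound over integers $R\ge\lfloor L^\eps\rfloor$ and over unit discs covering $B(z,L)$ proves the first claim of (i). The second follows from Theorem \ref{axis} and the Borel--Cantelli lemma.

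With $r=L^\eps$, we shall use (i) in the following form:
\begin{equation}\label{short}
\text{w.o.p.\ every arc meeting $B(z,L^2)$ with $x(q)-x(p)\le r$ has diameter at most $2r$.}
\end{equation}
In particular, the last visit to $x=s$ of the path from $(s,y)$ is within $2r$ of $(s,y)$. By (N), at integer times,
\begin{equation}\label{sandwich}
\Phi_{s,t}(y-3r)\le\pi^{(s,y)}(t)\le\Phi_{s,t}(y+3r).
\end{equation}
So (ii) follows from Theorem \ref{goal}(ii).
\end{proof}

From now on $\sigma>0$. Let $\Gamma_{s,t}(J)$ be the set of right ends of the crossings of $[s,t]$ whose left ends lie in $J$. Below, $J$ is an interval, and the estimates are uniform in $s$ and $J$.

\begin{lemma}\label{contract}
We have
\begin{equation}\label{onestep}
\pr\big[\diam\Gamma_{s,s+L}(J)>L^{0.42}\big]\le C|J|L^{-1/2}+L^{-0.01}.
\end{equation}
For every $b>0$,
\begin{equation}\label{manysteps}
\pr\big[\diam\Gamma_{s,s+L}(J)>L^b\big]\le C|J|L^{-1/2}+o(1).
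\end{equation}
The same bounds hold with the roles of left and right ends exchanged.
\end{lemma}

\begin{proof}
We may assume that $J=[y,y+d]$ with integers $y$ and $d\le\sqrt L$. Use the notation of Section \ref{sec:I} with $n=L$ and with the grid starting at $s$. Let $Y$ and $Y'$ be the chains started from $y-1$ and $y+d$, and let $H=Y'-Y\ge0$. Let $\tau$ be the first index at which $H\le3h$ or $H\ge\sqrt L$, with $\tau=N$ if there is no earlier one.

The total drift of $H$ is $O(Nr)=o(h)$. So $\esp[H_\tau]\le d+h$, and $\pr[H_\tau\ge\sqrt L]\le(d+h)/\sqrt L$. By \eqref{chain}, before time $\tau$ the drift of $H^2$ is at least $\sigma^2\ell$ per step. Hence
$$
\sigma^2\ell\,\esp[\tau]\le\esp[H_\tau^2]+o(1)\le3\sqrt L\,(d+h),
$$
and $\pr[\tau=N]\le C(d+h)/\sqrt L$. Optional stopping also gives $\esp[H_N;\,H_\tau\le3h]\le4h$.

By (N), $\Gamma_{s,s+L}(J)\subset[U_{s,s+L}(y-1),D_{s,s+L}(y+d+1)]$. By \eqref{close}, the length of this interval differs from $H_N$ by $O(Nr)$ in $L^1$. Markov's inequality now bounds the probability in \eqref{onestep} by $C(d+h)L^{-1/2}+ChL^{-0.42}$, which suffices.

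Thus \eqref{manysteps} holds for $b=0.42$. Suppose that it holds for $b$, and put $L'=L^{0.9}$. Cut the strip into a first part, a gap of width $r$, and a last part of width $L'$. Apply \eqref{onestep} to the first part. Outside its exceptional event, \eqref{short} shows that all crossings from $J$ finish with a crossing of the last part whose left end lies in one interval $J'$. We can take $J'$ with integer endpoints and length at most $2L^{0.42}$, determined by the first part. Since $|J'|=o(\sqrt{L'})$, (M) and the hypothesis give \eqref{manysteps} for $0.9b$. Iteration gives every $b>0$.

For the last claim, rotate the network by $\pi$ and reverse all arcs. This exchanges left and right ends and preserves every property used above. It also preserves the existence of crossings in $L\times L^\eps$ rectangles. By Section \ref{sec:fluct} and (N), such crossings exist w.o.p.\ for all $\eps$ exactly when $\sigma=0$. So the new network has positive $\sigma$ as well.
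\end{proof}

Up to here paths need not merge, as is the case in a flow. Now assume that the network is a forest as in Theorem \ref{web}(iii). Local finiteness will turn contraction into coalescence.

\begin{proposition}\label{BE}
The events $\{\#\Gamma_{s,s+L}(J)\ge2\}$ and $\{\Gamma_{s,s+L}(\R)\cap J\ne\emptyset\}$ each have probability at most $C|J|L^{-1/2}+o(1)$.
\end{proposition}

\begin{proof}
\emph{Step 1: both probabilities are $o(1)$ if $|J|\le L^{1/500}$.}
Let $I$ be the interval of length $2L$ with the same centre as $J$, and let $M=\#\Gamma_{s+1,s+L-1}(I)$. We work on an event of overwhelming probability on which the relevant crossings run from left to right and each relevant unit disc meets at most $r$ edges. Then each left end determines its right end.

Cut $I$ into intervals of length about $L^{0.45}$. Each contributes at most $CrL^{0.42}$ right ends if it contracts as in \eqref{onestep}, and at most $CrL^{0.45}$ in any case. So, on our event,
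$$
\esp[M]\le CrL\,(L^{-0.03}+L^{-0.01})\le L^{1-1/200}.
$$

Take $\lfloor L^{1-1/400}\rfloor$ lattice translates of either event. Choose the translations with horizontal components at most $1$ in size, and vertical components within $1$ of the successive multiples of $\frac12L^{1/400}$. All translated strips contain $[s+1,s+L-1]$, and the $2r$-neighbourhoods of the translates of $J$ are disjoint.

If a translate of the second event occurs, then by \eqref{short} and Theorem \ref{axis} its neighbourhood contains one of the $M$ right ends. If a translate of the first event occurs, there are two disjoint crossings. Its neighbourhood then contains two left ends, for $[s+1,s+L-1]$, whose right ends differ. By (N), in both cases at most $M$ translates occur. So each event has probability $O(L^{-1/400})$.

\emph{Step 2: general $J$.}
Cut the strip into two halves separated by a gap of width $r$. For the first event, apply \eqref{manysteps} with $b=1/1000$ to the left half. Outside its exceptional event, \eqref{short} shows that the first event implies the corresponding event for the right half and an interval of length $O(L^b)$. This interval is determined by the left half, and we conclude by (M) and Step 1.

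For the second event, apply the last claim of Lemma \ref{contract} to the right half, and then (M) and Step 1 to the left half.
\end{proof}

The first assertion of Theorem \ref{web}(iii) follows. Indeed, two paths that never meet would give integers $s,k$ with $\#\Gamma_{s,s+L}([-k,k])\ge2$ for all $L$. A bi-infinite path comes from $x=-\infty$, by Theorem \ref{web}(i). It would give $k$ with $\Gamma_{-L,0}(\R)\cap[-k,k]\ne\emptyset$ for all $L$. Both events have probability zero.

\section{Condition $T$ and identification of the limit.}\label{sec:T}

We finish the proof of Theorem \ref{web}(iii). Tightness comes from non-crossing, as in \cite{finr}. Extra paths are excluded by a variant of the argument of \cite{nrs}. By \eqref{short} and the Borel--Cantelli lemma, the paths $\pi^z$ have uniformly bounded slopes on bounded sets, so $\mathcal X_n\in\mathcal H$. Put $r=n^\eps$.

For rational $(s,y)$, choose a point of the forest to the left of the line $x=ns-1$ and within distance $n^{1/3}$ of $(ns,\sigma\sqrt n\,y)$. By Theorem \ref{axis}(ii) there is one w.o.p. Let $W_n^{s,y}$ be the rescaled path from this point. As in \eqref{sandwich}, before rescaling it lies between the two curves $\Phi_{ns,\cdot}(\sigma\sqrt n\,y\pm Cn^{1/3})$. By Theorem \ref{goal}(ii), these paths converge jointly to coalescing Brownian motions $W^{s,y}$. We call this family the skeleton; its closure is $\mathcal W$.

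For rational $s'<s$ put
$$K_n(s',s)=\Gamma_{ns',\,ns-r}(\R)/(\sigma\sqrt n).$$
The closed subsets of $\R$ form a compact metrizable space in the Fell topology. Given any subsequence, pass to a further one and use Skorohod's representation. We may then assume that all the $W_n^{s,y}$ converge almost surely, and that $K_n(s',s)\to K(s',s)$ almost surely. It suffices to show that $\mathcal X_n\to\mathcal W$ almost surely. Every path of $\mathcal W$ is a limit of paths of $\mathcal X_n$. So we must show that every sequence $\pi_n\in\mathcal X_n$ has a subsequence converging to a path of $\mathcal W$.

\smallskip
\emph{Equicontinuity.}
By \eqref{short} and (N), w.o.p.\ two unscaled paths that are more than $4r$ apart at an integer time keep their weak order afterwards, within any fixed macroscopic box. Fix such a box and a rational $\eta>0$. By the compactness of $\mathcal W$, there is a rational $\delta>0$ for which the skeleton paths started from $\delta\Z\times\eta\Z$ near the box move by less than $\eta/4$ in time $3\delta$. For large $n$ the same holds for their approximations.

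Whenever $(t,\pi_n(t))$ is in the box, it lies between two of these paths that started between $\delta$ and $2\delta$ earlier, at a distance between $\eta/2$ and $3\eta$ from each. So $\pi_n$ oscillates by at most $7\eta$ on $[t,t+\delta]$. By the Arzel\`a--Ascoli theorem a subsequence converges in $\Pi$ to a path $\pi$, and $\pi$ crosses no skeleton path. Comparison with distant skeleton paths shows that $\pi$ is either finite at all finite times of its domain or identically $\pm\infty$. In the latter case, and also if it starts at time $+\infty$, it belongs to $\mathcal W$.

\smallskip
\emph{Identification.}
By Proposition \ref{BE}, the probability that $K(s',s)$ meets an open interval of length $\eta$ is at most $C\eta/\sqrt{s-s'}$. So $K(s',s)$ has Lebesgue measure zero almost surely. By (M), applied across the gap $[ns-r,ns]$, it is independent of the skeleton paths started at time $s$.

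For rational $t>s$, let $E(s,t)$ be the set of $y$ such that $W^{s,y_1}(t)\ne W^{s,y_2}(t)$ for all rationals $y_1<y<y_2$. These are the jump points of the coalescing Brownian flow. They form a stationary point process of finite intensity. By independence, $K(s',s)\cap E(s,t)=\emptyset$ almost surely, for all rational $s'<s<t$.

Let $\pi$ start at time $s_0$, and take rationals $s_0<s'<s<t$. By \eqref{short}, $\pi(s)\in K(s',s)$. Hence $\pi(s)$ lies strictly between the starting points of two skeleton paths that have merged by time $t$. These points can be taken arbitrarily close to $\pi(s)$. Since $\pi$ crosses neither path, it agrees with them from time $t$ on. Letting $t\downarrow s_0$ and using the compactness of $\mathcal W$, we get $\pi\in\mathcal W$. This proves Theorem \ref{web}(iii). \qed

\section{Gaussian winding.}\label{sec:gauss}

\begin{proof}[Proof of Theorem \ref{fields}(ii)]
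The field has finite range, so (S) and (M) hold. By isotropy, the flow of $\theta+\varphi$ has the law of the flow of $\theta$ rotated by $\varphi$. Use coordinates in which $\mathbf e=(1,0)$.

First take $\varphi=\pi/2$. By Theorem \ref{axis}(ii), w.o.p.\ the orthogonal field $ie^{i\theta}$ has integral curves that cross $\{|y|\le2L\}$ upwards within distance $L^{2/3}$ of each of the lines $x=\pm L/3$. The field $e^{i\theta}$ points to the right of these curves everywhere along them, so no arc crosses them from right to left. An arc counted by $c(L)$ would have to do so. Hence there is no counterflow.

Now suppose that $\sigma=0$. Take $\varphi=L^{-4/5}$ and $R=[-L,L]\times[-L^{3/10},L^{3/10}]$. By rigidity, w.o.p.\ the path of $\theta$ from the origin leaves $R$ at a point with $|y|\le L^{1/10}$. For the same reason, w.o.p.\ the path of $\theta+\varphi$ leaves $R$ at a point with $|y|\ge\frac12L^{1/5}$.

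Let $g$ be a smooth function equal to $1$ on $R$ and supported within distance $1$ of $R$, with derivatives bounded uniformly in $L$. By the bound on the spectral density, the squared Cameron--Martin norm of $\varphi g$ is at most
$$C\varphi^2\|g\|^2_{H^m}\le CL^{-8/5}L^{13/10}\to0 .$$
So the total variation distance between the laws of $\theta$ and $\theta+\varphi$ on $R$ tends to zero. This is a contradiction.
\end{proof}

\appendix

\section{A stationary choice of the winding}

We prove Theorem \ref{fields}(i) by constructing a continuous argument of $b$ that satisfies (S) and (M). The idea that finite dependence confines a planar height function appears in \cite{hsw}.

Let $\theta$ be any continuous argument of $b$. Its increment along a curve is determined by $b$ on that curve. By stationarity there is $\kappa\in\R^2$ with $\esp[\theta(z+v)-\theta(z)]=\langle\kappa,v\rangle$. Put $\tilde\theta=\theta-\langle\kappa,\cdot\rangle$. W.o.p.\ $\theta$ oscillates by at most $L^\eps$ on each unit disc in $B(z,L^3)$.

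We first claim that, for $|v|\le L^2$,
\begin{equation}\label{incr}
|\tilde\theta(z+v)-\tilde\theta(z)|\le L^{4\eps}\quad\text{w.o.p.}
\end{equation}
This is clear if $|v|\le L^{2\eps}$. Otherwise join $z$ to $z+v$ by the two semicircles with this diameter, and remove their parts within $L^\eps$ of the endpoints. Let $J_1,J_2$ be the increments of $\theta$ along the two remaining curves, which are at distance at least $L^\eps$. W.o.p.\ both are within $CL^{2\eps}$ of the full increment. If $m$ is a median of $J_2$, then (M) gives
$$
\tfrac12\pr[J_1>m+2CL^{2\eps}]\le\pr[J_1>m+2CL^{2\eps},\,J_2\le m]+O(L^{-\infty})=O(L^{-\infty}).
$$
The other tail is similar. So w.o.p.\ the full increment is within $3CL^{2\eps}$ of $m$. By the moment assumption its mean is $m+O(L^{2\eps})$, and \eqref{incr} follows.

Let $A_L(z)$ be the average of $\tilde\theta$ over $z+[0,L]^2$. Let $v$ be horizontal with $|v|\le L^2$. Then $A_L(z+v)-A_L(z)$ is the average of $N=\lfloor L^{1-\eps}\rfloor$ centred variables, each determined by $b$ in a horizontal band of height $L/N$. By \eqref{incr}, all their $L^k$ norms are $O(L^{4\eps})$.

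Expand the $2k$-th moment of the average. By (M), a term is $O(L^{-\infty})$ unless each index is within $1$ of another index, and there are $O(N^k)$ terms of the latter kind. Since $k$ is arbitrary,
$$|A_L(z+v)-A_L(z)|\le L^{-1/3}\quad\text{w.o.p.}$$
The same holds for vertical $v$.

Now $A_{2L}(z)$ is the average of four values of $A_L$. So $A_{2^k}(z)$ converges almost surely to a limit $A$ that does not depend on $z$, and $|A_L(z)-A|\le CL^{-1/3}$ w.o.p.\ for dyadic $L$. The variable $e^{iA_L(z)}$ is determined by $b$ on its square. Applying (M) to two distant squares, we see that $e^{iA}$ has variance zero, so it is constant. A translation of $b$ by $v$ multiplies it by $e^{i\langle\kappa,v\rangle}$. Hence $\kappa=0$.

Fix a real $a_0$ with $e^{ia_0}=e^{iA}$, and choose the argument $\theta$ for which $A=a_0$. This choice commutes with translations, which gives (S). Take a dyadic $\ell$ of order $L^{\eps/2}$. W.o.p., on each of polynomially many squares of side $\ell$, $\theta$ is the unique continuous argument of $b$ whose average is within $\pi$ of $a_0$. So on a set of diameter at most $L$, w.o.p.\ $\theta$ is determined by $b$ in the $L^\eps/3$-neighbourhood of that set. Thus (M) for $b$ implies (M) for $\theta$. \qed

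\end{document}
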